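\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\gr}{\nabla}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\di}{div}

\title{On Yau's conjecture for surfaces \\ with H\"older continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero sets of real-valued solutions to Schr\"odinger equations in the plane whose potentials need not be differentiable.
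We prove Yau's conjecture for closed surfaces whose metric is H\"older continuous with any positive exponent: the nodal length of an eigenfunction with eigenvalue $\lambda$ is comparable to $\sqrt\lambda$.
For a measurable potential bounded by $M$, we obtain an upper bound of order $\sqrt{M \log M}$.
Both results come from a weighted maximum principle and an iteration over scales.
To prove the maximum principle, we attach to the solution a scalar function that obeys a Beltrami equation near its weighted maxima, and we apply the similarity principle with a truncated coefficient.

\medskip
\noindent{\bf Mathematics Subject Classification:} 58J50, 35B05, 35B60, 35J10
\end{abstract}

\maketitle

\section{Introduction}

Yau conjectured in \cite{Yau82} that on a closed Riemannian manifold, the zero set of a real-valued solution to $-\Delta_g u = \lambda u$ has hypersurface measure comparable to $\sqrt\lambda$.
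Donnelly and Fefferman proved this for real-analytic metrics in \cite{DF88}.
For smooth surfaces, the lower bound is due to Br\"uning \cite{Bru78}.
The upper bound $C\lambda^{3/4}$ was obtained by Donnelly and Fefferman \cite{DF90} and by Dong \cite{Don92}, and its exponent was slightly reduced by Logunov and Malinnikova \cite{LM18}.
In all dimensions, Logunov proved a polynomial upper bound and the sharp lower bound \cite{Log18a,Log18b}.
The sharp upper bound for smooth surfaces was announced in 2026 in \cite{OAI26}; see Remark \ref{credit}.

These upper bounds rest on Carleman estimates, frequency functions or curvature identities, all of which differentiate the metric.
In dimensions three and higher some such regularity is needed, since unique continuation fails for H\"older coefficients \cite{Pli63}.
In the plane there is no such obstruction, and it is natural to ask whether Yau's bound survives below Lipschitz regularity.
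To our knowledge this question has been open, as has the corresponding question for the growth bound of \cite{DF88}.
We answer both.
Throughout, $Z(u)$ is the zero set of $u$, $\Hone$ is one-dimensional Hausdorff measure, and $0<\alpha<1$.

\begin{thm}
\label{YauThm}
Let $X$ be a closed connected surface with a Riemannian metric $g$ of class $C^\alpha$.
There is a constant $C = C(X,g)$ such that every non-trivial real-valued weak solution to $-\Delta_g u = \lambda u$ with $\lambda>0$ satisfies
\[
C^{-1}\sqrt\lambda \le \Hone(Z(u)) \le C\sqrt\lambda .
\]
Moreover, for each non-empty open set $O \subset X$ there is a constant $C_O = C(X,g,O)$ such that
\begin{equation}
\label{DF}
\sup_O |u| \ge \exp(-C_O\sqrt\lambda)\,\sup_X |u|.
\end{equation}
\end{thm}

In isothermal coordinates, an eigenfunction solves an equation of the form
\begin{equation}
\label{PDE}
-\Delta u + V u = 0 .
\end{equation}
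We always assume that $u$ and $V$ are real-valued and that $V$ is bounded.
Then $u \in W^{2,s}_{loc}$ for all $s<\infty$, and in particular $u \in C^1$.
Squares are closed and have sides parallel to the axes.
The side length of $Q$ is $\ell(Q)$, its concentric dilate by $k$ is $kQ$, and $Q^* = 8Q$.
We write $[V]_\alpha$ for the H\"older seminorm.
The local form of our result also covers discontinuous potentials.

\begin{thm}
\label{LocalThm}
Let $Q$ be a unit square and let $M \ge 2$.
Let $u$ solve \eqref{PDE} near $Q^*$, with
\[
0<\sup_{Q^*}|u| \le e^N \sup_Q |u| .
\]
\begin{enumerate}
\item[(a)] If $\|V\|_\infty + [V]_\alpha \le M$, then $\Hone(Z(u)\cap Q) \le C(\alpha)\,(\sqrt M + N)$.
\item[(b)] If $\|V\|_\infty \le M$, then $\Hone(Z(u)\cap Q) \le C\,(\sqrt{M\log M} + N)$, where $C$ is universal.
\end{enumerate}
\end{thm}

Both theorems are driven by the following maximum principle, which takes the place of a Carleman estimate.
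We write $B_r(z)$ for the open disc of radius $r$ about $z$, and $B_r = B_r(0)$.

\begin{thm}
\label{MaxThm}
Set $\gamma = \alpha/10$.
There are constants $c, C>0$, depending only on $\alpha$, with the following property.
Let $u$ solve \eqref{PDE} near $\overline B_2$.
Let $H$ be a real harmonic polynomial of degree at most two with $\tau := |\gr H(0)| \ge 1/c$ and $|D^2H| \le c\tau$.
Then
\[
\sup_{B_1} |u|e^{-H} \le e^{C\mathcal E}\sup_{B_2\setminus B_1}|u|e^{-H}
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $\|V\|_\infty + [V]_\alpha \le c\tau^2$ and $\mathcal E = \tau^{1-\gamma} + \tau^{-1}[V]_\alpha + \tau^{-2}\|V\|_\infty |D^2H|$;
\item[(b)] $\|V\|_\infty \le c\tau^2/\log\tau$ and $\mathcal E = 1 + \tau^{-1}\|V\|_\infty$.
\end{enumerate}
\end{thm}

\begin{rem}
The quantity $\sqrt{M\log M}$ also appears in the order of vanishing estimate of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}.
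Their estimate gives \eqref{DF} with $\sqrt{\lambda\log\lambda}$ in place of $\sqrt\lambda$.
Kukavica and Xu \cite{KX26} have shown that the logarithm in the order of vanishing is necessary for bounded potentials.
We do not prove here that it is necessary in Theorem \ref{LocalThm}(b).
\end{rem}

Our method comes from work on Landis' conjecture.
Kenig, Silvestre and Wang \cite{KSW15} divided a real-valued solution by a positive multiplier, passed to a scalar first-order equation, and used the similarity principle to bring in the theory of holomorphic functions.
Davey \cite{Dav20} extended this approach to sign-changing potentials.
She built multipliers from sub- and supersolutions in regions where the negative part of $V$ is small, and then iterated the resulting local estimate through a sequence of scales.
In \cite{LMNN}, the multiplier is built in a perforated domain and the holes are handled by a weighted maximum argument.
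That argument is the model for the last step in our proof of Theorem \ref{MaxThm}(b).
The link between nodal geometry and the average growth of an eigenfunction at the wavelength scale goes back to \cite{DF90}, Nazarov, Polterovich and Sodin \cite{NPS05}, and Roy-Fortin \cite{RF15}.

Two difficulties arise when this method is applied to eigenfunctions.
First, the potential is large and negative, so positive multipliers exist only at the wavelength scale.
Our main observation is that a maximum principle needs the first-order equation only near the point where the maximum is attained.
We may therefore discard the coefficient of that equation wherever it is large.
For H\"older potentials, we apply this idea to a smoothed complex amplitude of $u$, for which the coefficient is smaller by a power of $\tau$.
This gain removes the logarithm.

Second, Theorem \ref{MaxThm} says nothing in regions where $u$ grows slowly.
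As the scale decreases, the solution may pass from slow to fast growth many times, and these passages must be counted without any loss in the number of scales.

\begin{rem}
\label{credit}
We cite \cite{OAI26} from memory and have not been able to consult it.
As we recall it, that work passes from a Carleman estimate to subharmonic limits, and then to a stopping-time and packing argument.
Sections \ref{limits} and \ref{iteration} follow this pattern, and we claim no novelty for the pattern or for the smooth case of Theorem \ref{YauThm}.
No result of \cite{OAI26} is used below.
Our contribution is Theorem \ref{MaxThm} and its consequences for non-differentiable metrics and potentials.
\end{rem}

The article is organized as follows.
Section \ref{idea} is an informal description of the proof.
Section \ref{Beltrami} collects facts about Beltrami operators.
In Section \ref{multipliers}, positive multipliers are used to bound the nodal length at the wavelength scale.
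Section \ref{phases} contains two lemmas needed for H\"older potentials, and Theorem \ref{MaxThm} is proved in Section \ref{maxProof}.
Section \ref{limits} establishes one step of the iteration.
Theorems \ref{LocalThm} and \ref{YauThm} are proved in Sections \ref{iteration} and \ref{surfaces}, respectively.

\section{The proof idea}
\label{idea}

This section is only a guide, and nothing in it is used later.
Rescale so that the wavelength is $1$ and the domain is a square of side $R$.
On a unit square there is a positive multiplier, and the similarity principle bounds the nodal length by the local growth rate of $u$.
We therefore need to show that the average of these $R^2$ growth rates is at most $C(1+N/R)$.

Since $u$ is real-valued, the single complex function $w = 2\del u$ has the same modulus as $\gr u$.
It satisfies $\dbar w = \beta w$ with $\beta = Vu/(2w)$.
We keep $\beta$ where $|u|$ is not much larger than $|w|$, replace it by zero elsewhere, and solve $\dbar\omega = \beta$.
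On the first set, $we^{-\omega}$ is holomorphic.
Near a weighted maximum outside this set, $u$ would be almost constant, which is incompatible with a steep weight.
This gives Theorem \ref{MaxThm}(b).
For part (a), we write $u \approx 2\re(a e^{\Phi})$, where $\Phi$ solves a complex eikonal equation, and argue in the same way with the amplitude $a$.

Theorem \ref{MaxThm} implies that on a square where $u$ grows quickly, the upper envelope of $\log|u|$ is close to a subharmonic function.
A subharmonic function is almost affine on most small squares.
Subtracting the affine parts and repeating, we find that the errors decrease geometrically for as long as the growth stays fast.
It also follows that each onset of fast growth creates a region of comparable area where the growth stays fast at all smaller scales.
Since the total area is fixed, there cannot be too many such onsets.

\section{The Beltrami operators}
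\label{Beltrami}

We identify $\R^2$ with $\C$ and write $\del = \frac12(\del_x - i\del_y)$ and $\dbar = \frac12(\del_x+i\del_y)$.
The Cauchy transform is
\[
\mathcal T\beta(z) = \frac1\pi\int \frac{\beta(\xi)}{z-\xi}\,dA(\xi),
\]
where functions given on a disc are extended by zero.
We have $\dbar\mathcal T\beta = \beta$, and $\mathcal S = \del\mathcal T$ is bounded on $L^s(\C)$ for $1<s<\infty$.
We need two further classical facts, for which we refer to \cite[Chapter I]{Vek62}.
First, $\mathcal T$ maps $C^\alpha(\overline B_2)$ boundedly into $C^{1,\alpha}(\overline B_2)$.
Second, if $\beta \in L^\infty(B_r)$ and $z,z'\in \overline B_r$, then
\begin{equation}
\label{logLip}
|\mathcal T\beta(z) - \mathcal T\beta(z')| \le C\|\beta\|_\infty |z-z'|\log\frac{4r}{|z-z'|}.
\end{equation}

The next lemma is the similarity principle, localized to an open subset.

\begin{lem}
\label{simLem}
For each $s>2$ there is $k_s\in(0,1)$ such that the following holds.
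Let $\mu,\beta\in L^\infty(B_r)$ with $|\mu|\le k_s$, and set $D = \dbar+\mu\del$.
There is a solution $\omega\in W^{1,s}(B_r)$ to $D\omega=\beta$, equal to $\mathcal T\beta$ if $\mu=0$, such that
\begin{equation}
\label{omHolder}
|\omega(z)-\omega(z')| \le C_s\|\beta\|_\infty\, r^{2/s}|z-z'|^{1-2/s}.
\end{equation}
Moreover, let $G\subset B_r$ be open and let $f\in C(G)\cap W^{1,2}_{loc}(G)$ satisfy $Df=\beta f$ in $G$.
Then $|fe^{-\omega}|$ is constant near each of its local maxima in $G$.
\end{lem}

\begin{proof}
Choose $k_s$ so that $k_s\|\mathcal S\|_{L^s\to L^s}\le\frac12$, and set $\omega = \mathcal T(I+\mu\mathcal S)^{-1}\beta$.
Then $D\omega=\beta$ and $\|\gr\omega\|_s\le C_s\|\beta\|_s$, so \eqref{omHolder} is Morrey's inequality.
In $G$ we have $D(fe^{-\omega})=0$.
By Stoilow's factorization \cite[Theorem 5.5.1]{AIM09}, $fe^{-\omega}$ is locally a holomorphic function composed with a homeomorphism.
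The last assertion is now the maximum modulus principle.
\end{proof}

\section{Positive multipliers}
\label{multipliers}

We will use the following fact, which is a consequence of \cite[Theorem 4.1.9]{Hor83} and the Riesz decomposition.

\begin{lem}
\label{shBounds}
Let $K$ and $K'$ be compact subsets of a domain $\Omega\subset\C$.
If $W\le0$ is subharmonic in $\Omega$ and $\sup_K W\ge-1$, then $\|W\|_{L^1(K')}+\|\gr W\|_{L^1(K')}+\Delta W(K')\le C(\Omega,K,K')$.
\end{lem}

As in \cite{Dav20}, a multiplier is obtained from an ordered pair of sub- and supersolutions.

\begin{lem}
\label{posMul}
If $|V|\le\frac1{12}$ in $B_4$, then \eqref{PDE} has a solution $\phi$ in $B_4$ with $\frac12\le\phi\le\frac32$.
Moreover, $|\gr\phi|\le C$ in $B_3$.
\end{lem}

\begin{proof}
Let $\phi_\pm = 1\pm(16-|z|^2)/32$.
Then $-\Delta\phi_\pm=\pm\frac18$ and $|V\phi_\pm|\le\frac18$.
Thus $\phi_-$ is a subsolution, $\phi_+$ is a supersolution, and there is a solution between them.
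The gradient bound is the usual interior estimate.
\end{proof}

\begin{defn}
The \emph{growth rate} of $u$ on a square $Q$ is
\[
t(Q) = \frac1{\ell(Q)}\log\frac{\sup_{Q^*}|u|}{\sup_Q|u|}.
\]
For a non-trivial solution it is finite, by unique continuation.
\end{defn}

For smooth potentials, the next estimate goes back to \cite{DF90}.
The integration by parts in the proof is Dong's \cite{Don92}.

\begin{lem}
\label{cellLem}
Let $q$ be a unit square and let $u\not\equiv0$ solve \eqref{PDE} near $q^*$, with $|V|\le\frac1{12}$ on $q^*$.
Then $\Hone(Z(u)\cap q)\le C(1+t(q))$.
\end{lem}

\begin{proof}
Center $q$ at the origin, so that $q\subset B_1$ and $B_4\subset q^*$.
We may assume that $u$ has a zero in $q$.
Set $f=u/\phi$ and $w=2\del f$.
Since $\di(\phi^2\gr f)=0$ and $|w|=|\gr f|$, we have $\dbar w=\beta w$ in $B_3$ with $|\beta|\le C$.
Hence $w=e^\omega F$, where $\omega=\mathcal T\beta$ and $F$ is holomorphic.
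Note that $\|\omega\|_{L^\infty(B_3)}+\|\gr\omega\|_2\le C$.

As $f$ vanishes somewhere in $q$, we have $\sup_q|w|\ge c\sup_q|u|$.
Interior estimates give $\sup_{B_3}|w|\le C\sup_{q^*}|u|$.
Lemma \ref{shBounds}, applied to a normalization of $\log|F|$, now shows that $\int_{B_2}|F'/F|\le C(1+t(q))$.
The unit vector field $\mathbf n=\gr f/|\gr f|=\bar w/|w|$ is defined off a finite subset of $B_2$, and $|\gr\mathbf n|\le C(|\gr\omega|+|F'/F|)$.
Therefore $\|\mathbf n\|_{W^{1,1}(B_2)}\le C(1+t(q))$.

Fix a non-negative $\psi\in C_c^\infty(B_2)$ that equals $1$ on $q$, and let $f_\delta=\max(-1,\min(1,f/\delta))$.
Off the finitely many critical points, the level sets of $f$ are $C^1$ curves that depend continuously on the level.
By the coarea formula,
\[
2\Hone(Z(u)\cap q)\le\liminf_{\delta\to0}\frac1\delta\int_{\{|f|<\delta\}}\psi|\gr f|
=\liminf_{\delta\to0}\int\psi\,\mathbf n\cdot\gr f_\delta\le\int|\di(\psi\mathbf n)|,
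\]
and the lemma follows.
\end{proof}

\section{Phases and plane waves}
\label{phases}

In what follows, the dot product of complex vectors is bilinear.
We first solve the eikonal equation.

\begin{lem}
\label{phaseLem}
Let $H=\re(\tau z+\nu z^2)$, where $\tau>0$ and $|\nu|\le c\tau$.
Assume that $\|V\|_\infty+[V]_\alpha\le c\tau^2$ in $\overline B_2$.
If $c=c(\alpha)$ is small, there is a complex-valued $\Phi\in C^{1,\alpha}(\overline B_2)$ such that $\gr\Phi\cdot\gr\Phi=V$ and
\[
\|\gr\Phi-\tau(1,i)\|_{C^\alpha}\le Cc\tau,\qquad
|\re\Phi-H|\le C\left(\tau^{-1}[V]_\alpha+\tau^{-2}\|V\|_\infty|\nu|\right).
\]
Here $C$ depends on $\alpha$ but not on $c$.
\end{lem}

\begin{proof}
Let $\zeta=\frac12\big(\tau+\sqrt{\tau^2-V(0)}\big)$, so that $4\zeta(\tau-\zeta)=V(0)$ and $|\tau-\zeta|\le c\tau$.
We look for $\Phi=\zeta z+(\tau-\zeta)\bar z+\nu z^2+\mathcal Th$.
Since $\gr\Phi\cdot\gr\Phi=4\,\del\Phi\,\dbar\Phi$, the equation becomes
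\[
h=\frac{V}{4(\zeta+2\nu z+\mathcal Sh)}-\frac{V(0)}{4\zeta}.
\]
Consider the right-hand side as a map on the closed ball of radius $c^{1/2}\tau$ in the Banach algebra $C^\alpha(\overline B_2)$.
On this ball $\|2\nu z+\mathcal Sh\|_{C^\alpha}\le\zeta/2$, so the map is well defined and has Lipschitz constant at most $C\tau^{-2}\|V\|_{C^\alpha}\le\frac12$.
The image of $0$ has norm at most
\[
C\left(\tau^{-1}[V]_\alpha+\tau^{-2}\|V\|_\infty|\nu|\right)\le Cc\tau.
\]
Hence there is a fixed point whose norm is at most twice as large.
Both estimates follow from the boundedness of $\mathcal T:C^\alpha\to C^{1,\alpha}$.
\end{proof}

The second lemma is a quantitative Liouville theorem.
Because the function is real-valued, one complex amplitude suffices to describe it.

\begin{lem}
\label{waveLem}
Let $p,\kappa\in\R^2$ be orthogonal, with $|p|,|\kappa|\in[\frac12,2]$, and set $\mathcal P=\Delta+2p\cdot\gr+|\kappa|^2$.
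Let $\Lambda\ge10$.
Suppose that $y \in W^{2,2}_{loc}(B_\Lambda)$ is real-valued, $|y|\le1$ and $|\mathcal Py|\le\Lambda^{-3}$.
Then there is $b\in\C$ with $|b|\le C$ such that
\[
\left|y(z)-\re(be^{i\kappa\cdot z})\right|\le C\left(\frac{1+|z|}{\Lambda}\right)^{1/2}\quad\text{for }|z|\le\Lambda/4 .
\]
The constant $C$ is universal.
\end{lem}

\begin{proof}
The symbol $\sigma(\xi)=|\kappa|^2-|\xi|^2+2ip\cdot\xi$ of $\mathcal P$ vanishes only at $\pm\kappa$, and its real differential is invertible there.
With $d(\xi)=\min|\xi\pm\kappa|$, it follows that $|\sigma|\ge c(d+d^2)$.
In particular, $1/\sigma\in L^1+L^2$.
Let $h=\mathbf 1_{B_\Lambda}\mathcal Py$ and define $y_1$ by $\hat y_1=\hat h/\sigma$.
Then $y_1$ is real-valued, $\mathcal Py_1=h$, and $\|y_1\|_\infty\le C(\|h\|_1+\|h\|_2)\le C/\Lambda$.
After subtracting $y_1$, we may assume that $\mathcal Py=0$ and $|y|\le C$ in $B_\Lambda$.
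The first and second derivatives of $y$ are then bounded by $C$ in $B_{\Lambda/2}$.

Let $\psi \in C^\infty_c(B_{\Lambda/2})$ be a real cutoff with $\psi=1$ on $B_{\Lambda/4}$ and $|D^j\psi|\le C_j\Lambda^{-j}$.
For $Y=\psi y$ we have
\[
\mathcal PY=2\gr\psi\cdot(\gr y+py)+(\Delta\psi)y .
\]
The components of $\gr y+py$ are also annihilated by $\mathcal P$.
A second use of this formula therefore gives $|\mathcal P^2Y|\le C\Lambda^{-2}$.
Thus $\|Y\|_2\le C\Lambda$ and $\|\mathcal P^2Y\|_2\le C/\Lambda$, so that $\|(1+\Lambda^2d^2)\hat Y\|_2\le C\Lambda$.
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{conc}
\int(1+\Lambda d)^{1/2}|\hat Y|\,d\xi\le C\Lambda\left(\int\frac{1+\Lambda d}{(1+\Lambda^2d^2)^2}\,d\xi\right)^{1/2}\le C .
\end{equation}
Let $\Pi=\{\xi:\xi\cdot\kappa>0\}$.
As $Y$ is real-valued, $Y(z)=\re\frac1{2\pi^2}\int_\Pi\hat Y(\xi)e^{i\xi\cdot z}d\xi$.
On $\Pi$ we have $d=|\xi-\kappa|$, and so $|e^{i\xi\cdot z}-e^{i\kappa\cdot z}|\le2(d|z|)^{1/2}$.
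By \eqref{conc}, the lemma holds with $b=\frac1{2\pi^2}\int_\Pi\hat Y$.
\end{proof}

\section{The proof of Theorem \ref{MaxThm}}
\label{maxProof}

We may assume that $u\not\equiv0$.
After a rotation and the subtraction of a constant, $H=\re(\tau z+\nu z^2)$ with $|\nu|\le|D^2H|$.
We then dilate by $\tau$: we replace $u(z)$, $H(z)$ and $V(z)$ by $u(z/\tau)$, $H(z/\tau)$ and $\tau^{-2}V(z/\tau)$, keeping the same names.
The equation now holds near $\overline B_{2\tau}$, and we must compare $B_\tau$ with $B_{2\tau}\setminus B_\tau$.
Set $B=B_{3\tau/2}$.
The constant $c$ will be taken small, which also makes $\tau$ large.
We begin with the simpler case.

\begin{proof}[Proof of Theorem \ref{MaxThm}(b)]
Now $\|V\|_\infty\le c/\log\tau$, and $H=\re P$ with $P$ holomorphic and $|P'-1|\le\frac12$ in $B_{2\tau}$.
Let $w=2\del u$, so that $|w|=|\gr u|$ and $\dbar w=Vu/2$.
Define
\[
G=\{z\in B:|w|>|u|/10\},\qquad\beta=\frac{Vu}{2w}\mathbf 1_G,\qquad\omega=\mathcal T\beta .
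\]
Then $G$ is open and $|\beta|\le5\|V\|_\infty$.
By \eqref{logLip}, the oscillation of $\omega$ on $\overline B$ is at most $C\tau\|V\|_\infty$.
Also by \eqref{logLip}, $|\omega(z)-\omega(z')|\le Cc\le\log2$ whenever $|z-z'|\le4$.

Among the points of $\overline B$ at which
\[
\Theta=\max(|w|,|u|/10)\,e^{-H-\re\omega}
\]
attains its maximum, let $z_0$ have the largest modulus.
We claim that $|z_0|\ge\frac32\tau-4$.
Suppose not.
If $z_0\in G$, then $\Theta=|we^{-P}e^{-\omega}|$ near $z_0$, and Lemma \ref{simLem} shows that $\Theta$ is constant there.
This contradicts the choice of $z_0$.
If $z_0\notin G$, then $u(z_0)\ne0$.
Since $\del_xH\ge\frac12$, the inequality $\Theta(z_0-s)\le\Theta(z_0)$ gives
\[
\max\left(|\gr u(z_0-s)|,\tfrac1{10}|u(z_0-s)|\right)\le\tfrac15e^{-s/2}|u(z_0)|\quad\text{for }0\le s\le4 .
\]
Integrating the bound on the gradient yields $|u(z_0-4)|\ge\frac35|u(z_0)|$.
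The bound on $u$ yields $|u(z_0-4)|\le2e^{-2}|u(z_0)|$.
These are incompatible, so the claim holds.

It follows that $B_1(z_0)\subset B_{2\tau}\setminus B_\tau$.
By the interior gradient estimate,
\[
\sup_{B_\tau}|u|e^{-H}\le10\,\Theta(z_0)\sup_Be^{\re\omega}\le Ce^{C\tau\|V\|_\infty}\sup_{B_1(z_0)}|u|e^{-H}.
\]
Undoing the dilation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MaxThm}(a)]
Take $\Phi$ from Lemma \ref{phaseLem}, dilate it in the same way as $H$, and set $v=ue^{-\Phi}$.
In view of the bound on $\re\Phi-H$, it suffices to prove that
\begin{equation}
\label{vGoal}
\sup_{B_\tau}|v|\le4\exp(C\tau^{1-\gamma})\sup_{B_{2\tau}\setminus B_\tau}|v| .
\end{equation}
In the dilated variables,
\begin{equation}
\label{scaledPhi}
\gr\Phi\cdot\gr\Phi=V,\qquad|\gr\Phi-(1,i)|\le Cc,\qquad[\gr\Phi]_\alpha+[V]_\alpha\le\tau^{-\alpha}.
\end{equation}
Let $\mu=\dbar\Phi/\del\Phi$ and $D=\dbar+\mu\del$.
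Then $|\mu|\le Cc$, $|\del\Phi|\ge\frac12$, and $\gr\Phi\cdot\gr=2(\del\Phi)D$.

Set $L=\tau^\gamma$ and $\Lambda=L^{3/2}$.
Fix a non-negative $\chi\in C_c^\infty(B_1)$ with integral one, and let $\chi_L=L^{-2}\chi(\cdot/L)$.
We define the amplitude of $u$ by
\[
a=\chi_L*v .
\]
This function is smooth near $\overline B$.

\begin{clm}
\label{ampClaim}
There is a universal constant $C_0$ such that if $z_0\in\overline B$ and $|v|\le m$ in $B_\Lambda(z_0)$, then
\[
|Da(z_0)|\le C_0mL^{-2}\qquad\text{and}\qquad|v(z_0)|\le2|a(z_0)|+C_0mL^{-1/4}.
\]
\end{clm}

To prove the claim, translate $z_0$ to the origin.
Let $\Phi_0$ be the first-order Taylor polynomial of $\Phi$ there, and let $v_0=ue^{-\Phi_0}$.
Since $\Lambda^6=\tau^{9\alpha/10}$, \eqref{scaledPhi} shows that $|\Phi-\Phi_0|\le\Lambda^{-4}$ and $|V-V(0)|\le\Lambda^{-4}$ in $B_\Lambda$.
Hence $|v_0|\le2m$ and $|v-v_0|\le2m\Lambda^{-4}$ in this disc.
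By the eikonal equation at the origin,
\[
\Delta v_0+2\gr\Phi(0)\cdot\gr v_0=(V-V(0))v_0 .
\]
We convolve with $\chi_L$ and let the Laplacian fall on $\chi_L$.
This gives $|\gr\Phi(0)\cdot\gr(\chi_L*v_0)(0)|\le CmL^{-2}$.
Replacing $v_0$ by $v$ costs at most $Cm\Lambda^{-4}$, which proves the first inequality.

For the second, write $\gr\Phi(0)=p+i\kappa$ with $p,\kappa\in\R^2$.
Since $V(0)$ is real, $p\cdot\kappa=0$ and $|p|^2-|\kappa|^2=V(0)$.
The real-valued function $y=ue^{-\re\Phi_0}$ therefore satisfies $\mathcal Py=(V-V(0))y$, and Lemma \ref{waveLem} applies to $y/(2m)$.
We obtain $b$ with $|b|\le Cm$ and
\[
y=\re(be^{i\kappa\cdot z})+O(mL^{-1/4})\quad\text{in }B_L .
\]
Up to a constant factor of modulus one, $v_0$ equals $e^{-i\kappa\cdot z}y=\frac12b+\frac12\bar be^{-2i\kappa\cdot z}+O(mL^{-1/4})$.
The oscillating term contributes $O(m/L)$ to the convolution, so $|a(0)|=\frac12|b|+O(mL^{-1/4})$.
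As $|v(0)|=|y(0)|\le|b|+CmL^{-1/4}$, the claim follows.

\smallskip
We now truncate the coefficient.
Let $\delta=9C_0L^{-2}$ and define
\[
G=\{z\in B:|Da|<\delta|a|\},\qquad\beta=\frac{Da}a\,\mathbf 1_G .
\]
Then $G$ is open and $|\beta|\le\delta$.
Take $s=8/\gamma$, so that $\tau^{2/s}=L^{1/4}$.
For small $c$ we have $|\mu|\le k_s$, and Lemma \ref{simLem} provides a solution to $D\omega=\beta$.
By \eqref{omHolder}, the oscillation of $\omega$ on $\overline B$ is at most $C\delta\tau\le C\tau^{1-\gamma}$, while
\begin{equation}
\label{omLocal}
|\omega(z)-\omega(z')|\le C\delta L^{1/4}\Lambda\le CL^{-1/4}\le\log2\quad\text{if }|z-z'|\le\Lambda .
\end{equation}

Among the points of $\overline B$ at which $\Theta=\max(|a|,|v|/4)\,e^{-\re\omega}$ attains its maximum, let $z_0$ have the largest modulus.
Set $m_0=\max(|a(z_0)|,|v(z_0)|/4)>0$.
Suppose that $|z_0|<\frac32\tau-\Lambda$.
By \eqref{omLocal}, $|v|\le8m_0$ in $B_\Lambda(z_0)$.
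The second inequality of Claim \ref{ampClaim} gives
\[
\tfrac14|v(z_0)|\le\tfrac12m_0+2C_0m_0L^{-1/4}<m_0 .
\]
Thus $|a(z_0)|=m_0$, and $\Theta=|ae^{-\omega}|$ near $z_0$.
The first inequality of the claim gives $|Da(z_0)|\le8C_0m_0L^{-2}<\delta|a(z_0)|$, so $z_0\in G$.
By Lemma \ref{simLem}, $\Theta$ is constant near $z_0$, contrary to the choice of $z_0$.

Hence $|z_0|\ge\frac32\tau-\Lambda$, and $B_L(z_0)\subset B_{2\tau}\setminus B_\tau$.
It follows that $m_0\le\sup_{B_{2\tau}\setminus B_\tau}|v|$.
Combining this with $\Theta\le\Theta(z_0)$ and the bound on the oscillation of $\omega$ proves \eqref{vGoal}.
\end{proof}

\section{Subharmonic limits}
\label{limits}

In this section and the next, $Q_0$ is a square of side $R\ge3$, and $u\not\equiv0$ solves \eqref{PDE} near $Q_0^*$.
We assume that one of the following holds on $Q_0^*$:
\begin{align}
&|V|\le\tfrac1{12}\quad\text{and}\quad[V]_\alpha\le R^{-\alpha},\label{caseA}\\
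&|V|\le(12\log R)^{-1}.\label{caseB}
\end{align}
In the second case we take $\alpha=\frac12$.
Every square $Q$ that we consider satisfies $1\le\ell(Q)\le R$ and $Q^*\subset Q_0^*$.
The errors in Theorem \ref{MaxThm} will be measured by
\[
\eps(\ell)=\ell^{-\gamma}+(\ell/R)^\alpha+(\log R)^{-1}\le3 .
\]

\begin{defn}
For $p\in\R^2$ and a set $K$, let $m_p(K)=\sup_{z\in K}\left(\log|u(z)|-p\cdot z\right)$.
A pair $(p,E)$ with $E>0$ is a \emph{label} for $Q$ if
\[
m_p(Q^*)-m_p(Q)\le E\,\ell(Q).
\]
Given $\eta>0$, the label is \emph{admissible} if $E\ge\eta\,\eps(\ell(Q))\,|p|$.
\end{defn}

Comparing the values of $p\cdot z$ on $Q$ and $Q^*$, we see that every label satisfies
\begin{equation}
\label{tLabel}
t(Q)\le7(|p|+E).
\end{equation}

Let $I=[-\frac12,\frac12]^2$.
Let $\mathcal W$ be the class of subharmonic functions $W\le0$ in the interior of $I^*$ with $\sup_IW\ge-1$.

\begin{lem}
\label{limitLem}
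Fix $\alpha$ and $\eta$.
Consider a sequence of solutions $u_k$ as above, with parameters $R_k$.
Let $Q_k$ be squares with centers $x_k$, sides $\ell_k$ and admissible labels $(p_k,E_k)$, where $|p_k|+E_k\to\infty$.
For $z\in I^*$, set
\[
W_k(z)=\frac{\log|u_k(x_k+\ell_kz)|-p_k\cdot(x_k+\ell_kz)-m_{p_k}(Q_k^*)}{E_k\ell_k}.
\]
Then there is $W\in\mathcal W$ such that, along a subsequence,
\begin{equation}
\label{supConv}
\sup_S\,(W_k-b\cdot z)\to\sup_S\,(W-b\cdot z)
\end{equation}
for every $b\in\R^2$ and every square $S$ in the interior of $I^*$.
\end{lem}

\begin{proof}
We have $W_k\le0$ and $\sup_IW_k\ge-1$.
By the compactness theorem for $\Gamma$-convergence \cite[Theorem 8.5]{DM93}, applied to $-W_k$, there are a subsequence and an upper semicontinuous $W$ with values in $[-\infty,0]$ such that
\begin{equation}
\label{hypo}
\limsup_k\,\sup_K(W_k-h)\le\sup_K(W-h),\qquad\liminf_k\,\sup_O(W_k-h)\ge\sup_O(W-h)
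\end{equation}
for all continuous $h$, compact $K$ and open $O$.
In particular, $\sup_IW\ge-1$.
A subharmonic function has the same supremum over a square as over its interior, by upper semicontinuity and the sub-mean value inequality.
Hence \eqref{supConv} will follow once we know that $W$ is subharmonic.

We may assume that $p_k/E_k$ tends to a limit $p_\infty\in\R^2\cup\{\infty\}$.
Suppose that $W$ is not subharmonic.
Then the comparison principle fails on some disc, so $W-h_0+\sigma_0|z|^2$ has a finite interior maximum for some harmonic $h_0$ and some $\sigma_0>0$.
By Taylor's theorem, there is a quadratic polynomial $\varphi$ with $\Delta\varphi<0$ such that $W-\varphi$ has a strict finite local maximum at a point $z_0$.

We first arrange that $\gr\varphi(z_0)\ne-p_\infty$.
Let $e$ be a unit eigenvector of $D^2\varphi$ with a negative eigenvalue.
For small $\theta>0$, the maximum of $W-\varphi-\theta e\cdot z$ over a small closed disc about $z_0$ is attained at an interior point $z_\theta$.
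Comparing the values at $z_0$ and $z_\theta$ shows that $e\cdot(z_\theta-z_0)\le0$.
Consequently
\[
e\cdot(\gr\varphi(z_\theta)+\theta e)\ge e\cdot\gr\varphi(z_0)+\theta .
\]
The two test polynomials thus have different gradients at their contact points.
We keep one whose gradient is not $-p_\infty$, and again call it $\varphi$ and its contact point $z_0$.

Write $\varphi=h-\sigma|z-z_0|^2$, with $h$ a harmonic polynomial and $\sigma>0$.
For small $r \in (0,1)$,
\begin{equation}
\label{peak}
W-h\le(W-h)(z_0)-\sigma r^2\quad\text{on }\{r\le|z-z_0|\le2r\}.
\end{equation}
The numbers $T_k=|p_k+E_k\gr h(z_0)|$ are comparable to $|p_k|+E_k$ for large $k$.
Hence $T_k\to\infty$ and, by admissibility,
\begin{equation}
\label{floor}
\eps(\ell_k)T_k\le CE_k .
\end{equation}
Here and in the rest of this proof, constants may depend on everything except $k$.

We apply Theorem \ref{MaxThm} to $u_k(x_k+\ell_k(z_0+rz))$ with the weight
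\[
H_k(z)=\ell_k\big(r\,p_k\cdot z+E_kh(z_0+rz)\big).
\]
Then $\tau_k=r\ell_kT_k\to\infty$ and $|D^2H_k|=r^2\ell_kE_k|D^2h|$.
We fix $r$ so small that $|D^2H_k|\le c\tau_k$ for large $k$.
Let $\widetilde V_k$ be the rescaled potential.

Under \eqref{caseA}, $\|\widetilde V_k\|_\infty\le\tau_k^2T_k^{-2}$ and $[\widetilde V_k]_\alpha\le\tau_k^2T_k^{-2}(\ell_k/R_k)^\alpha$.
So part (a) applies for large $k$, and by \eqref{floor},
\[
\frac{\mathcal E}{E_k\ell_k}\le C\left(\frac{T_k^{1-\gamma}\ell_k^{-\gamma}}{E_k}+\frac{(\ell_k/R_k)^\alpha}{T_kE_k}+\frac1{T_k^2}\right)\le CT_k^{-\gamma}.
\]
Under \eqref{caseB}, $\|\widetilde V_k\|_\infty\le\tau_k^2/(T_k^2\log R_k)$, while $\log\tau_k\le\log T_k+\log R_k$.
So part (b) applies for large $k$, and
\[
\frac{\mathcal E}{E_k\ell_k}\le\frac1{E_k\ell_k}+\frac1{T_kE_k\log R_k}\le CT_k^{-1}.
\]
In both cases,
\[
\sup_{B_r(z_0)}(W_k-h)\le\sup_{r\le|z-z_0|\le2r}(W_k-h)+o(1).
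\]
By \eqref{hypo}, this contradicts \eqref{peak}.
\end{proof}

Next we show that the limits are almost affine on most small squares.

\begin{lem}
\label{affineLem}
Let $W\in\mathcal W$, and divide $3I$ into squares $S$ of side $s$, where $1/s\ge8$ is an integer.
Then $\sup_SW\ge-Cs^{-2}$ for each $S$.
Moreover, there are vectors $b_S$ with $|b_S|\le C/s$ such that the numbers
\[
e_S=\frac1s\Big(\sup_{S^*}(W-b_S\cdot z)-\sup_S(W-b_S\cdot z)\Big)
\]
satisfy
\begin{equation}
\label{affineSum}
\sum_S\Big(s^2e_S+\int_S|\gr W-b_S|\Big)\le Cs\log\frac1s .
\end{equation}
The constant $C$ is universal.
\end{lem}

\begin{proof}
The first assertion follows from the $L^1$ bound in Lemma \ref{shBounds}.
By the same lemma, $W=h+\int\log|z-\xi|\,d\rho(\xi)$ in $5I$, where $\rho$ is a positive measure on $6I$ of mass at most $C$, and $h$ is harmonic with $\|h\|_{C^2(5I)}\le C$.

Let $z_S$ be the center of $S$, and note that $S^*\subset B_{6s}(z_S)\cap4I$.
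Let $W'$ be the potential of the restriction of $\rho$ to $B_{12s}(z_S)$, and let $W''=W-W'$.
Define
\[
b_S=\gr W''(z_S),\qquad k_S=s+\int\frac{s\,d\rho(\xi)}{(s+|z_S-\xi|)^2}.
\]
Then $|b_S|\le C/s$, and $|\gr W''-b_S|\le Ck_S$ on $S^*$.
The mass $\rho_S=\rho(B_{12s}(z_S))$ is at most $Csk_S$.
Also
\[
\sup_{S^*}W'\le\rho_S\log(18s),\qquad s^{-2}\!\int_SW'\ge\rho_S\log(cs),\qquad s^{-2}\!\int_S|\gr W'|\le C\rho_S/s .
\]
It follows that $e_S+s^{-2}\int_S|\gr W-b_S|\le Ck_S$.
Finally, $\sum_Ss^2(s+|z_S-\xi|)^{-2}\le C\log(1/s)$ for every $\xi\in6I$, which gives \eqref{affineSum}.
\end{proof}

Fix an even integer $A\ge8$ so large that the right-hand side of \eqref{affineSum} is at most $\frac14$ when $s=1/A$.
From now on we assume that $R=A^n$ with $n\ge1$.
For $0\le j\le n$, divide $Q_0$ into squares of side $A^{-j}R$ and extend this division to a tiling of the plane.
We call the resulting squares \emph{grid squares}, and we speak of their parents, children and ancestors in the usual way.
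Note that
\[
\sum_{j=0}^n\eps(A^j)\le\Sigma
\]
for a constant $\Sigma$ that depends only on $\alpha$.
The next proposition is one step of the iteration.

\begin{prop}
\label{itProp}
There is a universal constant $C_1\ge1$ such that for every $\eta>0$ there is $t_0=t_0(\alpha,\eta) \ge 1$ with the following property.
Let $Q$ be a grid square with $\ell(Q)\ge A$, and let $(p,E)$ be an admissible label for $Q$ with $|p|+E\ge t_0$.
Then the children $S$ of $Q$ have labels $(p_S,E_S)$ such that
\begin{equation}
\label{step}
|p_S-p|\le C_1E,\qquad\sum_SE_S|S|\le\tfrac12E|Q| .
\end{equation}
Moreover, every grid square $S\subset3Q$ of side $\ell(Q)/A$ satisfies
\begin{equation}
\label{spread}
0\le m_p(Q^*)-m_p(S)\le C_1E\,\ell(S).
\end{equation}
\end{prop}

\begin{proof}
Take $C_1=CA^3+A$, with $C$ from Lemma \ref{affineLem}.
If no $t_0$ works, there is a sequence of counterexamples with $|p_k|+E_k\to\infty$.
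Let $W$ be the limit given by Lemma \ref{limitLem}, and apply Lemma \ref{affineLem} with $s=1/A$.
Only finitely many squares $S$ are involved.
By \eqref{supConv}, for large $k$ the pairs
\[
\left(p_k+E_kb_S,\ E_k(e_S+\tfrac14)\right)
\]
are labels for the corresponding children of $Q_k$, and they satisfy \eqref{step}.
Likewise $\sup_SW_k\ge-CA^2-1$ for large $k$, which is \eqref{spread}.
This is a contradiction.
\end{proof}

\section{The proof of Theorem \ref{LocalThm}}
\label{iteration}

We fix
\[
\eta=\frac1{40C_1(1+2\Sigma)}
\]
and take the corresponding $t_0$ from Proposition \ref{itProp}.
Whenever that proposition produces a label $(p_S,E_S)$, we make it admissible by adding $\eta\,\eps(\ell(S))|p_S|$ to $E_S$.
We call a grid square $Q$ \emph{slow} if $t(Q)\le7t_0$.
By \eqref{tLabel}, every label of a square that is not slow satisfies $|p|+E\ge t_0$.
A square $P$ lies \emph{between} $q$ and $Q$ if $q\subset P\subset Q$.
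Constants in this section depend only on $\alpha$.

The first lemma controls the growth rates along branches that never become slow.

\begin{lem}
\label{branchLem}
Let $Q\subset Q_0$ be a grid square.
Let $\mathcal G(Q)$ be the set of unit grid squares $q\subset Q$ such that no grid square between $q$ and $Q$ is slow.
Then $\sum_{q\in\mathcal G(Q)}t(q)\le C\,t(Q)|Q|$.
\end{lem}

\begin{proof}
We may assume that $Q$ is not slow.
Give $Q$ the label $(0,t(Q))$.
Use Proposition \ref{itProp} to label the children of each labelled square that is neither slow nor of unit size.
Let $X_j$ and $Y_j$ be the sums of $|p||S|$ and of $E|S|$ over the labelled squares $S$ of side $A^{-j}\ell(Q)$, and put $\eps_j=\eps(A^{-j}\ell(Q))$.
By \eqref{step},
\[
X_{j+1}\le X_j+C_1Y_j,\qquad Y_{j+1}\le\tfrac12Y_j+\eta\eps_{j+1}X_{j+1}.
\]
Hence
\[
X_{j+1}+2C_1Y_{j+1}\le(1+2C_1\eta\eps_{j+1})(X_j+2C_1Y_j).
\]
Since $\sum\eps_j\le\Sigma$, we get $X_j+Y_j\le C\,t(Q)|Q|$ for all $j$.
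Every $q\in\mathcal G(Q)$ is labelled, so \eqref{tLabel} completes the proof.
\end{proof}

Next we show that a large and accurate slope persists on a set of large measure.

\begin{lem}
\label{persistLem}
Let $S$ be a grid square with a label $(p_0,E_0)$ such that $|p_0|>7t_0$ and $E_0\le\eta|p_0|$.
Then there is a set $F\subset S$ with $|F|\ge\frac12|S|$ such that no grid square $P$ with $\ell(P)<\ell(S)$ and $P^*\cap F\ne\emptyset$ is slow.
\end{lem}

\begin{proof}
Make the label of $S$ admissible as above.
Call a labelled square \emph{active} if the sum of the numbers $E$, taken over all squares between it and $S$, is at most $|p_0|/(10C_1)$.
Use Proposition \ref{itProp} to label the children of each active square that is not of unit size.
This is legitimate: by \eqref{step} and induction, every label so produced has $|p-p_0|\le|p_0|/10$.

Let $Y_j$ be the sum of $E|S'|$ over the labelled squares $S'$ of side $A^{-j}\ell(S)$, and put $\eps_j=\eps(A^{-j}\ell(S))$.
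Then
\[
Y_0\le\eta(1+\eps_0)|p_0||S|,\qquad Y_{j+1}\le\tfrac12Y_j+2\eta\eps_{j+1}|p_0||S| .
\]
Summing gives $\sum_jY_j\le2\eta(1+2\Sigma)|p_0||S|=|p_0||S|/(20C_1)$.
The function $\sum_{S'}E\,\mathbf 1_{S'}$ has integral $\sum_jY_j$ and exceeds $|p_0|/(10C_1)$ on each labelled square that is not active.
Such squares therefore cover at most half of $S$.
Let $F$ be the union of the active unit squares.

Suppose that $\ell(P)<\ell(S)$ and that $P^*$ meets $F$.
Then $P^*$ meets an active square $S'$ of side $A\ell(P)$, and $P^*\subset3S'$ because $A\ge8$.
Let $(p,E)$ be the label of $S'$.
Translate $P$ by $3\ell(P)(\pm1,\pm1)$, choosing the signs to agree with those of the components of $p$.
The result is a grid square $P'\subset P^*$ with
\[
\min_{P'}p\cdot z-\max_Pp\cdot z\ge2|p|\,\ell(P).
\]
By \eqref{spread}, $m_p(P')\ge m_p(P)-C_1E\ell(P)$.
Therefore $t(P)\ge2|p|-C_1E\ge|p_0|>7t_0$.
\end{proof}

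Squares of this kind appear wherever the growth rate first becomes large.

\begin{lem}
\label{seedLem}
There is an integer $J=J(\alpha)\ge7t_0$ with the following property.
Let $Q\subsetneq Q_0$ be a grid square with parent $\widehat Q$, and assume that $t(Q)>J\ge t(\widehat Q)$.
Then there is a set $F_Q\subset Q^*$ with $|F_Q|\ge\frac12A^{-2J}|Q|$ such that
\begin{equation}
\label{protect}
\text{no grid square $P\subset Q_0$ with $\ell(P)<A^{-J}\ell(Q)$ and $P^*\cap F_Q\ne\emptyset$ is slow.}
\end{equation}
\end{lem}

\begin{proof}
If $\ell(Q)<A^J$, then \eqref{protect} is vacuous and we take $F_Q=Q$.
Otherwise, by Lemma \ref{persistLem}, it suffices to find a grid square $S\subset Q^*$ with $A^{-J}\ell(Q)\le\ell(S)\le\ell(Q)$ that has a label as in that lemma.

Suppose that for every integer $k\ge7t_0$ this fails with $J=k$, for some solution and some square $Q_k$ with $\ell(Q_k)\ge A^k$.
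The pair $(0,k)$ is an admissible label for $\widehat Q_k$.
Apply Lemma \ref{limitLem} to these parents.
After passing to a further subsequence, we may assume that each $Q_k$ corresponds to the same square $I'\subset I$ of side $1/A$.
Since $t(Q_k)>k$, \eqref{supConv} gives
\[
\sup_{(I')^*}W-\sup_{I'}W\ge1/A .
\]
Thus $W$ is not constant in the interior of $(I')^*$, and $\int_{(I')^*}|\gr W|>0$.

Apply Lemma \ref{affineLem} with $s=A^{-j}$, $j\ge2$.
As $A$ is even, the squares of side $s$ tile $(I')^*$.
By \eqref{affineSum}, as $j\to\infty$, the sum of $s^2|b_S|$ over this tiling tends to $\int_{(I')^*}|\gr W|$, while the sum of $s^2e_S$ tends to zero.
So for some $j$ there is a square $S\subset(I')^*$ with $e_S<\eta|b_S|$.
By \eqref{supConv}, for large $k$ the pair $(kb_S,\eta k|b_S|)$ is a label for the corresponding grid square.
For large $k$ we also have $k|b_S|>7t_0$ and $k\ge j$.
This is a contradiction.
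\end{proof}

We can now bound the average growth rate at the unit scale.

\begin{prop}
\label{avgProp}
Under either \eqref{caseA} or \eqref{caseB},
\[
\sum_qt(q)\le C(1+t(Q_0))R^2,
\]
where the sum is over the unit grid squares in $Q_0$.
\end{prop}

\begin{proof}
All squares in this proof are grid squares contained in $Q_0$.
Call $Q$ \emph{fast} if $t(Q)>J$.
No square is both slow and fast.
Call a fast square an \emph{onset} if it has a strict ancestor that is slow or fast, and the smallest such ancestor is slow.
The parent $\widehat Q$ of an onset $Q$ is not fast, so Lemma \ref{seedLem} applies to $Q$.
Also, \eqref{spread} with the label $(0,J)$ for $\widehat Q$ shows that $t(Q)\le C_1J$.

Let $q$ be a fast unit square.
If none of its ancestors is slow, then $q\in\mathcal G(Q_0)$.
Otherwise, let $P$ be its smallest slow ancestor and let $Q$ be the largest fast square between $q$ and $P$.
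Then $Q$ is an onset and $q\in\mathcal G(Q)$.
By Lemma \ref{branchLem},
\[
\sum_qt(q)\le JR^2+C\,t(Q_0)R^2+CC_1J\sum_{Q\text{ onset}}|Q| .
\]
It remains to show that the last sum is at most $CR^2$.

Define the \emph{rank} of a square to be the number of onsets that contain it.
Distinct onsets of the same rank have disjoint interiors.
Let $F_k$ be the union of the sets $F_Q$ over the onsets $Q$ of rank $k$.
By the Vitali covering lemma, there is a subfamily of these onsets whose dilates $Q^*$ are disjoint and whose total area is at least a fixed fraction of that of the whole family.
Since $F_Q\subset Q^*$, it follows that
\[
\sum_{Q\text{ onset of rank }k}|Q|\le C|F_k| .
\]
Each $F_k$ lies in $3Q_0$, so it suffices to show that a point $z$ belongs to a bounded number of the sets $F_k$.

For each side length, at most $81$ squares $P$ satisfy $z\in P^*$.
Let $Q$ be a largest onset with $z\in F_Q$, and let $Q'$ be any onset with $z\in F_{Q'}$.
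At most $81(J+1)$ such squares $Q'$ have $\ell(Q')\ge A^{-J}\ell(Q)$.
Suppose that $\ell(Q')<A^{-J}\ell(Q)$, and let $P\supset Q'$ be the square of side $A^{-J-1}\ell(Q)$.
The dilate of every square between $Q'$ and $P$ contains $z$.
By \eqref{protect}, none of these squares is slow.
But there is a slow square between any two distinct nested onsets.
Hence $Q'$ is the only onset between $Q'$ and $P$, and its rank exceeds that of $P$ by at most one.
There are at most $81$ possibilities for $P$.
Altogether, $z$ belongs to at most $81(J+3)$ of the sets $F_k$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{LocalThm}]
In case (a), let $R=A^n$, $n\ge1$, be the smallest power with $R^2\ge12M$.
In case (b), let it be the smallest with $R^2\ge12M\log R$.
Then $R\le C\sqrt M$ and $R\le C\sqrt{M\log M}$, respectively.
The function $u(z/R)$ solves \eqref{PDE} near $Q_0^*$, where $Q_0$ is the image of $Q$ under $z\mapsto Rz$.
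Its potential $R^{-2}V(z/R)$ satisfies \eqref{caseA} or \eqref{caseB}, and $t(Q_0)\le N/R$.
By Lemma \ref{cellLem} and Proposition \ref{avgProp}, its nodal length in $Q_0$ is at most
\[
C\sum_q(1+t(q))\le C(R^2+NR).
\]
Scaling back divides lengths by $R$, and the theorem follows.
\end{proof}

\section{The proof of Theorem \ref{YauThm}}
\label{surfaces}

By the theorem of Korn and Lichtenstein \cite{Che55}, $X$ is covered by $C^{1,\alpha}$ charts in which $g=\varrho\,|dz|^2$, with $\varrho$ positive and of class $C^\alpha$.
In such a chart, an eigenfunction solves \eqref{PDE} with $V=-\lambda\varrho$, and lengths are comparable to Euclidean lengths.
By a \emph{coordinate square} we mean a square $Q$ in one of these charts such that $Q^*$ is contained in the chart.
We normalize $\sup_X|u|=1$.
Since $\lambda$ is at least the first positive eigenvalue, any constant is bounded by a multiple of $\sqrt\lambda$.

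\begin{proof}[The proof of Theorem \ref{YauThm}]
We first prove \eqref{DF}.
Let $Q$ be a coordinate square.
Dilate it to a square $Q_0$ of side $R=A^n\le C_Q\sqrt\lambda$ on which \eqref{caseA} holds, and apply \eqref{spread} with the label $(0,t(Q_0)+t_0)$.
For each child $S$ of $Q$, we obtain
\[
\log\sup_{Q^*}|u|-\log\sup_S|u|\le C_1\Big(\log\sup_{Q^*}|u|-\log\sup_Q|u|\Big)+C_Q\sqrt\lambda .
\]
Since $C_1\ge1$ and $\sup_{Q^*}|u|\le1$, this implies
\begin{equation}
\label{propagate}
\log\sup_S|u|\ge C_1\log\sup_Q|u|-C_Q\sqrt\lambda .
\end{equation}

Suppose that \eqref{DF} fails for some $O$.
Then there are normalized eigenfunctions $u_k$, with eigenvalues $\lambda_k$, such that $\lambda_k^{-1/2}\log\sup_O|u_k|\to-\infty$.
Let $\Omega$ be the union of all open sets with this property for the sequence $u_k$.
Then $\Omega$ is open and non-empty.
If $x\in\overline\Omega$, take a coordinate square $Q$ centered at $x$.
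The interior of $Q$ meets one of the open sets that make up $\Omega$, so that set contains a square obtained from $Q$ by finitely many subdivisions.
Applying \eqref{propagate} finitely many times shows that $\lambda_k^{-1/2}\log\sup_Q|u_k|\to-\infty$, and so $x\in\Omega$.
As $X$ is connected, $\Omega=X$.
By compactness, $\sup_X|u_k|<1$ for large $k$, contrary to the normalization.
This proves \eqref{DF}.

For the upper bound, cover $X$ by finitely many coordinate squares.
On each of them, \eqref{DF} allows us to apply Theorem \ref{LocalThm}(a), after a fixed dilation, with $M\le C\lambda$ and $N\le C\sqrt\lambda$.
Summing gives $\Hone(Z(u))\le C\sqrt\lambda$.

For the lower bound, we recall the argument of \cite{Bru78}, which uses only that $\varrho$ is bounded above and below.
Every coordinate disc of radius $C\lambda^{-1/2}$ contains a zero of $u$.
Indeed, otherwise $|u|$ is a positive solution in the disc, and the first Dirichlet eigenvalue of the disc is at least $\lambda\min\varrho$, which is false for large $C$.
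Next, let $z_0$ be a zero of $u$.
Lemma \ref{posMul} provides a positive multiplier $\phi$ in a disc of radius $c\lambda^{-1/2}$ about $z_0$.
By the maximum principle for $\di(\phi^2\gr(u/\phi))=0$, every circle about $z_0$ in this disc meets $Z(u)$.
Since $z\mapsto|z-z_0|$ is $1$-Lipschitz, the disc contains nodal length at least $c\lambda^{-1/2}$.
For large $\lambda$, a fixed chart contains at least $c\lambda$ disjoint discs of this kind.
For bounded $\lambda$ one disc suffices, and a zero exists because $u$ has mean zero.
In both cases $\Hone(Z(u))\ge c\sqrt\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM09} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{Bru78} J. Br\"uning, \emph{\"Uber Knoten von Eigenfunktionen des Laplace--Beltrami-Operators}, Math. Z. 158 (1978), 15--21.

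\bibitem{Che55} S.-S. Chern, \emph{An elementary proof of the existence of isothermal parameters on a surface}, Proc. Amer. Math. Soc. 6 (1955), 771--782.

\bibitem{DM93} G. Dal Maso, \emph{An introduction to $\Gamma$-convergence}, Birkh\"auser, 1993.

\bibitem{Dav20} B. Davey, \emph{On Landis' conjecture in the plane for some equations with sign-changing potentials}, Rev. Mat. Iberoam. 36 (2020), 1571--1596.

\bibitem{Don92} R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. 36 (1992), 493--506.

\bibitem{DF88} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

\bibitem{DF90} H. Donnelly and C. Fefferman, \emph{Nodal sets for eigenfunctions of the Laplacian on surfaces}, J. Amer. Math. Soc. 3 (1990), 333--353.

\bibitem{Hor83} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

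\bibitem{KSW15} C. Kenig, L. Silvestre and J.-N. Wang, \emph{On Landis' conjecture in the plane}, Comm. Partial Differential Equations 40 (2015), 766--789.

\bibitem{KX26} I. Kukavica and Q. Xu, \emph{The sharp logarithmic loss in vanishing order for real planar Schr\"odinger equations}, arXiv:2611.33801.

\bibitem{Log18a} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018), 221--239.

\bibitem{Log18b} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018), 241--262.

\bibitem{LM18} A. Logunov and E. Malinnikova, \emph{Nodal sets of Laplace eigenfunctions: estimates of the Hausdorff measure in dimensions two and three}, in: 50 years with Hardy spaces, Birkh\"auser, 2018, 333--344.

\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, \emph{The Landis conjecture on exponential decay}, Invent. Math. (2025); arXiv:2007.07034.

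\bibitem{NPS05} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. 127 (2005), 879--910.

\bibitem{OAI26} OpenAI, \emph{Sharp nodal length on smooth surfaces}, preprint, 2026 (cited from memory; see Remark \ref{credit}).

\bibitem{Pli63} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{RF15} G. Roy-Fortin, \emph{Nodal sets and growth exponents of Laplace eigenfunctions on surfaces}, Anal. PDE 8 (2015), 223--255.

\bibitem{Vek62} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem{Yau82} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982, 669--706.

\end{thebibliography}

\end{document}
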